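# Out(F₃) is linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed $\mathrm{Out}(F_3)$ in the extended mapping class group of a sphere with eight marked points, and hence in $\mathrm{GL}_{336}(\mathbb C)$. This settles the last case of the linearity problem for automorphism groups of free groups, left open by Formanek and Procesi in 1992. The sphere is the surface of a cube, and a Nielsen automorphism acts by opposite half-twists along two parallel edges.

## 1. Introduction

### Previous results

Formanek and Procesi [FP] proved that $\mathrm{Aut}(F_n)$ is not linear for $n\ge3$. It follows that $\mathrm{Out}(F_n)$ is not linear for $n\ge 4$. Avni and Gelander [AG] recently reproved and strengthened their theorem. These groups also do not embed in mapping class groups, by Brendle and Hamidi-Tehrani [BHT].

On the positive side, $\mathrm{Out}(F_2)=\mathrm{GL}_2(\mathbb Z)$, and $\mathrm{Aut}(F_2)$ is linear by Dyer–Formanek–Grossman [DFG] and Krammer [Kr1]. Braid groups are linear [Bi, Kr2], as are the mapping class groups of punctured spheres [BB, Ko].

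The remaining group is $\mathrm{Out}(F_3)$. Its linearity is a question of Bridson and Vogtmann [BV, §2.4] and is Problem 15.103 of the Kourovka Notebook (see [Bu, §4.2]). Its representations have been studied in [GL, Ki, TW], but no faithful one was known.

### New results

Let $\mathrm{SOut}(F_3)$ be the preimage of $\mathrm{SL}_3(\mathbb Z)$ in $\mathrm{Out}(F_3)$. Write $\mathrm{Mod}$ for the orientation-preserving mapping class group and $\mathrm{Mod}^{\pm}$ for the extended one. Marked points may be permuted.

**Theorem A.** *There is an injective homomorphism $\Psi:\mathrm{Out}(F_3)\to \mathrm{Mod}^{\pm}(S_{0,8})$ taking $\mathrm{SOut}(F_3)$ into $\mathrm{Mod}(S_{0,8})$. Consequently $\mathrm{Out}(F_3)$ embeds in $\mathrm{GL}_{336}(\mathbb C)$, and $\mathrm{Out}(F_n)$ is linear if and only if $n\le 3$.*

Injectivity comes from a splitting theorem. Let $H$ be a handlebody of genus three. Let $\mathcal H^{\pm}\le \mathrm{Mod}^{\pm}(\partial H)$ consist of the classes that extend over $H$.

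**Theorem B.** *The natural map $\pi:\mathcal H^{\pm}\to\mathrm{Out}(\pi_1H)=\mathrm{Out}(F_3)$ has a homomorphic section $\Phi$. Its image commutes with a hyperelliptic involution of $\partial H$, and $\Phi(\mathrm{SOut}(F_3))$ preserves orientation.*

**Corollary C.** *A finite-index subgroup $\Gamma_0$ of $\mathrm{Out}(F_3)$ embeds in the pure braid group $P_7$. Moreover:*

1. *$\Gamma_0$ is poly-free, and any two of its elements either commute or generate a free group of rank two.*
2. *$\mathrm{Out}(F_3)$ has asymptotic dimension at most $5$.*
3. *$\mathrm{Out}(F_3)$ has the rapid decay property and satisfies the Farrell–Jones conjecture.*
4. *$\mathrm{Out}(F_3)$ acts properly by semisimple isometries on a proper CAT(0) space.*

Finally, let $\mathrm{IO}_3$ be the kernel of $\mathrm{Out}(F_3)\to\mathrm{GL}_3(\mathbb Z)$. It is finitely generated, by classical work of Nielsen and Magnus.

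**Theorem D.** *The group $\mathrm{IO}_3$ is linear, but none of its representations over a local field is a quasi-isometric embedding.*

### The idea

For $N\lhd\Gamma$, consider the fiber product
$$\Gamma\times_N\Gamma=\{(\gamma,\gamma w):\gamma\in\Gamma,\ w\in N\}.$$
Tsouvalas [Ts] showed that every linear representation of this group grows, on long commutators, as though it extended to the direct product $\Gamma\times\Gamma$. He used this as an obstruction. We use it to find a representation.

Let $F_3=\langle a,b,c\rangle$ and $F_2=\langle a,b\rangle$. The automorphisms that preserve $F_2$ and send $c$ into $F_2cF_2$ form, in $\mathrm{Out}(F_3)$, the fiber product
$$\mathrm{Aut}(F_2)\times_{\mathrm{Inn}(F_2)}\mathrm{Aut}(F_2).$$
There is one such subgroup for each of $a,b,c$. Tsouvalas's principle suggests looking for an overgroup in which all three are completed to direct products, up to finite index and centers. In that overgroup, a Nielsen automorphism should split into two commuting factors.

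Since $\mathrm{SAut}(F_2)\cong B_4/Z(B_4)$ [DFG], we need three interlocking pairs of commuting copies of the braid group $B_4$. The three pairs of opposite faces of a cube provide them. Each defining relation of $\mathrm{SOut}(F_3)$ lies in one of the three fiber products, so it can be checked one factor at a time. A further hint was the cubic symmetry that Bridson [Br] found in flats of Nielsen automorphisms.

Theorems A and B use this idea from [Ts], but their proofs do not depend on its estimates. Theorem D uses the estimates directly.

## 2. A presentation of SOut(F₃)

Maps are composed from right to left, and $\bar x=x^{-1}$. Identify $a,b,c$ with the standard basis of $\mathbb R^3$, and $\bar a,\bar b,\bar c$ with their negatives. Let $X$ be the set of these six letters. For $x,y\in X$, the condition $x\perp y$ means $y\ne x,\bar x$. In that case the cross product $x\times y$ lies in $X$. Signed permutation matrices act on both $\mathbb R^3$ and $F_3$.

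For $x\perp y$, let $E_{xy}$ be the automorphism that sends $x$ to $xy$ and fixes the letters other than $x,\bar x$.

**Theorem (Gersten [Ge]; restated in [He, Theorem 2.1]).** *The group $\mathrm{SAut}(F_3)$ is presented by the generators $E_{xy}$, for $x\perp y$, and the following relations:*

- **(G1)** $E_{x\bar y}=E_{xy}^{-1}$.
- **(G2)** $E_{xy}E_{uv}=E_{uv}E_{xy}$ if $x\notin\{u,v,\bar v\}$ and $y\notin\{u,\bar u\}$.
- **(G3)** $E_{yu}^{-1}E_{xy}^{-1}E_{yu}E_{xy}=E_{xu}$ if $x,y,u$ are pairwise orthogonal.
- **(G4)** $w_{xy}=w_{\bar x\bar y}$, where $w_{xy}=E_{\bar y\bar x}E_{\bar xy}E_{yx}$.
- **(G5)** $w_{xy}^4=1$.

The sources compose from left to right, so we have reversed their words.

For fixed $y$, the four automorphisms $E_{xy}$ commute, and their product is the inner automorphism $g\mapsto \bar ygy$. We therefore obtain a presentation of $\mathrm{SOut}(F_3)$ by adding:

- **(G6)** $\prod_{x\perp y}E_{xy}=1$ for each $y\in X$.

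## 3. The cube and its double cover

### 3.1. Half-twists

Let $S=\partial[-1,1]^3$, with its eight vertices marked. This is our model of $S_{0,8}$.

For $x\in X$, the *face $x$* is $\{p\in S:p\cdot x=1\}$. It lies in the interior of the disc
$$D_x=\{p\in S:p\cdot x\ge0\},$$
which contains four marked points. Note that $\partial D_x=\partial D_{\bar x}$.

For $x\perp y$, let $\ell_{xy}=\ell_{yx}$ be the edge common to the faces $x$ and $y$. It is parallel to $x\times y$. Let $t_{xy}=t_{yx}$ be the half-twist along $\ell_{xy}$, anticlockwise as seen from outside the cube.

This convention has the following effect. Suppose the marked points $p,q,r$ are, in anticlockwise order, the vertices of a triangle containing no other marked point. Then the half-twist along $pq$ carries the arc $qr$ to the arc $pr$, up to isotopy.

**Lemma 1.** *The following hold in $\mathrm{Mod}(S_{0,8})$.*

- **(R1)** *Half-twists along disjoint edges commute.*
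- **(R2)** *The element $\delta_x=t_{xy}\,t_{x,x\times y}\,t_{x\bar y}$ does not depend on the choice of $y\perp x$.*
- **(R3)** $\delta_x^4=\delta_{\bar x}^4$.

These are standard braid relations; compare [Se]. We include the proof to fix the orientations.

*Proof.* (R1) is clear.

Fix $x$ and $y_1\perp x$, and put $y_{i+1}=x\times y_i$, with indices modulo $4$. The edges $\ell_{xy_i}$ run anticlockwise around the face $x$. Write $\ell_{xy_i}=v_iv_{i+1}$ and $s_i=t_{xy_i}$. We work in the mapping class group $B_4$ of the marked disc $D_x$, relative to its boundary.

The triangles $v_2v_3v_4$ and $v_1v_2v_4$ are both anticlockwise. Hence $s_2$ carries $v_3v_4$ to the diagonal $v_2v_4$, and $s_1$ carries this diagonal to $v_1v_4$. Therefore $(s_1s_2)s_3(s_1s_2)^{-1}=s_4$, that is,
$$s_1s_2s_3=s_4s_1s_2.$$
Since $y_1$ was arbitrary, (R2) follows.

The elements $s_1,s_2,s_3$ are Artin generators of $B_4$. Thus $\delta_x^4=(s_1s_2s_3)^4$ is the Dehn twist about $\partial D_x$, with the same handedness as the Dehn twists $s_i^2$ [FM, Chapter 9]. Handedness depends only on the orientation of $S$, and not on a choice of side of the curve. Since $\partial D_x=\partial D_{\bar x}$, (R3) follows. ∎

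### 3.2. The handlebody

Write the circle $\mathbb R/4\mathbb Z$ as the union of $I=[-1,1]$ and $J=[1,3]$. In the torus $(\mathbb R/4\mathbb Z)^3$, put
$$H=(I\times I\times I)\cup(J\times I\times I)\cup(I\times J\times I)\cup(I\times I\times J).$$
This is a handlebody of genus three. It is a regular neighborhood of the rose formed by the three coordinate circles through $0$. Identify $\pi_1(H,0)$ with $F_3$ by letting $x\in X$ be the loop
$$s\longmapsto -sx,\qquad 0\le s\le4.$$

The surface $\Sigma=\partial H$ is the union of twelve squares. On each square, one coordinate equals $1$ or $-1$, another ranges over $I$, and the third ranges over $J$. This is the standard Heegaard surface of the three-torus, whose symmetries were studied by Johnson [Joh].

The involution $\iota(p)=(2,2,2)-p$ exchanges $I$ and $J$ in each coordinate, so it preserves $\Sigma$. Its fixed points are the eight points $(\pm1,\pm1,\pm1)$.

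Fold $\mathbb R/4\mathbb Z$ onto $I$ by the map that is the identity on $I$ and is $s\mapsto2-s$ on $J$. Folding all three coordinates gives a map
$$f:\Sigma\to S.$$
It takes each square homeomorphically onto a face, and its fibers are the orbits of $\iota$. Thus $f$ is the double cover branched over the eight vertices, and $\iota|_\Sigma$ is a hyperelliptic involution.

The preimage of $\ell_{xy}$ is the straight circle
$$\gamma_{xy}=\{p:p\cdot x=p\cdot y=1\}.$$
The half-twist $t_{xy}$ lifts to a Dehn twist $T_{xy}$ about $\gamma_{xy}$. These twelve Dehn twists all have the same handedness.

**Lemma 2.** *The elements $T_{xy}$ satisfy (R1)–(R3) in $\mathrm{Mod}(\Sigma)$.*

*Proof.* Disjoint edges have disjoint preimages, which gives (R1).

A homeomorphism of the marked disc $D_x$ fixing its boundary pointwise has a unique lift to $f^{-1}(D_x)$ fixing the boundary pointwise. Extending this lift by the identity gives the usual homomorphism $B_4\to\mathrm{Mod}(\Sigma)$, with $t_{xy}\mapsto T_{xy}$ [FM, §9.4]. We proved (R2) in $B_4$, so it holds for the $T_{xy}$.

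Since $D_x$ contains an even number of branch points, $f^{-1}(\partial D_x)$ has two components. The boundary twist $\delta_x^4$ lifts to the product of the Dehn twists about these two curves. This product is the same for $x$ and $\bar x$, which gives (R3). ∎

## 4. The homomorphisms

**Proposition 3.** *Let $G$ be a group with elements $t_{xy}=t_{yx}$, indexed by the edges of the cube and satisfying (R1)–(R3). Then*
$$\boxed{\,E_{xy}\longmapsto e_{xy}:=t_{xz}\,t_{x\bar z}^{-1},\qquad z=x\times y,\,}$$
*defines a homomorphism $\mathrm{SOut}(F_3)\to G$.*

*Proof.* The two edges used in $e_{xy}$ are the sides of the face $x$ that are parallel to $y$. By (R1), elements attached to parallel edges commute, as do elements attached to edges of opposite faces.

Throughout the proof, $z=x\times y$. Thus $y\times z=x$ and $z\times x=y$.

**(G1).** Replacing $y$ by $\bar y$ exchanges $z$ and $\bar z$, and so inverts $e_{xy}$.

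**(G2).** The conditions leave two cases. If $u=\bar x$, then $e_{xy}$ and $e_{uv}$ use opposite faces. Otherwise $u\in\{z,\bar z\}$ and $v\in\{y,\bar y\}$, so every edge involved is parallel to $y$. In both cases the elements commute.

**(G3).** Put
$$s_1=t_{xy},\qquad s_2=t_{xz},\qquad s_3=t_{x\bar y},\qquad s_4=t_{x\bar z}.$$
Then
$$e_{xy}=s_2s_4^{-1},\qquad e_{xz}=s_3s_1^{-1},\qquad e_{yz}=s_1t_{\bar xy}^{-1}.$$
Using $s_2s_4=s_4s_2$ and (R2), we get
$$e_{xy}^{-1}\,s_1\,e_{xy}=s_2^{-1}(s_4s_1s_2)s_4^{-1}=s_2^{-1}(s_2s_3s_4)s_4^{-1}=s_3.\tag{1}$$

The letter $u$ in (G3) is $z$ or $\bar z$. Put $\sigma=1$ or $\sigma=-1$ accordingly, so that $e_{yu}=e_{yz}^{\sigma}$ and $e_{xu}=e_{xz}^{\sigma}$. The element $t_{\bar xy}$ belongs to the face $\bar x$, so it commutes with every $s_i$. Hence (1) gives
$$e_{yu}^{-1}e_{xy}^{-1}e_{yu}e_{xy}
=s_1^{-\sigma}\,e_{xy}^{-1}s_1^{\sigma}e_{xy}
=s_1^{-\sigma}s_3^{\sigma}
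=e_{xu}.$$

**(G4) and (G5).** We have $\bar y\times\bar x=\bar x\times y=y\times x=\bar z$. Separating the factors that belong to the opposite faces $z$ and $\bar z$ gives
$$\begin{aligned}
e_{\bar y\bar x}\,e_{\bar xy}\,e_{yx}
&=(t_{\bar y\bar z}t_{\bar yz}^{-1})(t_{\bar x\bar z}t_{\bar xz}^{-1})(t_{y\bar z}t_{yz}^{-1})\\
&=(t_{\bar z\bar y}\,t_{\bar z\bar x}\,t_{\bar zy})\,(t_{zy}\,t_{z\bar x}\,t_{z\bar y})^{-1}\\
&=\delta_{\bar z}\,\delta_z^{-1}.
\end{aligned}$$
The last equality uses (R2) and $\bar z\times\bar y=z\times y=\bar x$.

The result depends only on $z$. Since $\bar x\times\bar y=z$, this proves (G4). The elements $\delta_z$ and $\delta_{\bar z}$ commute, so (R3) gives $(\delta_{\bar z}\delta_z^{-1})^4=1$. This proves (G5).

**(G6).** List the letters orthogonal to $y$ as $x_1,\dots,x_4$, with $x_{i+1}=x_i\times y$ and indices modulo $4$. Then $\bar x_{i+1}=x_{i-1}$. Put $r_i=t_{x_ix_{i+1}}$. The four corresponding edges are parallel to $y$, so the $r_i$ commute. Since $e_{x_iy}=r_ir_{i-1}^{-1}$, the product of the four elements $e_{x_iy}$ is $1$. ∎

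Lemmas 1 and 2 now give homomorphisms
$$\begin{aligned}
\Psi&:\mathrm{SOut}(F_3)\to\mathrm{Mod}(S_{0,8}),& E_{xy}&\mapsto t_{xz}t_{x\bar z}^{-1},\\
\Phi&:\mathrm{SOut}(F_3)\to\mathrm{Mod}(\Sigma),& E_{xy}&\mapsto T_{xz}T_{x\bar z}^{-1}.
\end{aligned}$$

We extend both to $\mathrm{Out}(F_3)$. Let $\varepsilon$ be the automorphism that inverts $a$, $b$ and $c$. It has order two and determinant $-1$. Thus
$$\mathrm{Out}(F_3)=\mathrm{SOut}(F_3)\rtimes\langle\varepsilon\rangle,\qquad \varepsilon E_{xy}\varepsilon=E_{\bar x\bar y}.$$

The involution $\nu(p)=-p$ preserves $S$, $H$ and $\Sigma$, and reverses their orientations. It commutes with $\iota$ and with $f$. Since it reverses orientation, $\nu t_{xz}\nu=t_{\bar x\bar z}^{-1}$. Therefore
$$\nu\,\Psi(E_{xy})\,\nu=t_{\bar x\bar z}^{-1}\,t_{\bar xz}=\Psi(E_{\bar x\bar y}).$$
The same computation applies to $\Phi$. Sending $\varepsilon$ to $\nu$ thus defines extensions
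$$\Psi:\mathrm{Out}(F_3)\to\mathrm{Mod}^{\pm}(S_{0,8}),\qquad \Phi:\mathrm{Out}(F_3)\to\mathrm{Mod}^{\pm}(\Sigma).$$

The following property holds for the generators, and hence for every $\varphi\in\mathrm{Out}(F_3)$.

> **(L)** The class $\Phi(\varphi)$ has a representative that commutes with $\iota$ and covers a representative of $\Psi(\varphi)$.

## 5. Injectivity

The map $\pi_1\Sigma\to\pi_1H$ is onto. Hence a class in $\mathcal H^{\pm}$ determines an outer automorphism of $\pi_1H$, independently of its extension over $H$. This defines the homomorphism $\pi$ of Theorem B.

**Lemma 4.** *The class $\Phi(E_{xy})$ lies in $\mathcal H^{\pm}$, and $\pi\Phi(E_{xy})=E_{xy}$.*

*Proof.* Let $z=x\times y$, and use coordinates $(p,q,r)$ for the point $px+qy+rz$. The solid torus
$$V=\{(p,q,r):p,r\in I\}$$
lies in $H$, and $\pi_1(V,0)$ is generated by $y$.

In the $(p,r)$-square $I^2$, let $\alpha$ be the broken line from $(1,1)$ to $(\tfrac12,0)$ to $(1,-1)$. Put
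$$A=\{(p,q,r):(p,r)\in\alpha\}\subset V.$$
The interior of $A$ lies in the interior of $V$, and $\partial A=\gamma_{xz}\cup\gamma_{x\bar z}$. So $A$ is a properly embedded annulus in $H$.

Since $\tfrac12\le p\le1$ on $A$, this annulus misses the $y$- and $z$-petals of the rose. It meets the $x$-petal once, transversally, at the point $\tfrac12x$.

Choose a thin product neighborhood $A\times[0,1]$ that meets $\Sigma$ in $\partial A\times[0,1]$ and meets the rose in one fiber. Write $A=\alpha\times\mathbb R/4\mathbb Z$. Define a homeomorphism $h$ of $H$ by
$$h(\xi,q,s)=(\xi,q+4s,s)$$
on this neighborhood, and by the identity elsewhere.

On the two components of $\partial A\times[0,1]$, the map $h$ restricts to Dehn twists. They have opposite handedness, because the product identification of these two annuli reverses their boundary orientations. Hence $h$ or $h^{-1}$ restricts to $T_{xz}T_{x\bar z}^{-1}=\Phi(E_{xy})$. This proves the first assertion.

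The map $h$ fixes the loops $y$ and $z$. In the loop $x$, it inserts one circuit of the core of $A$ at the point $\tfrac12x$. The rest of that loop runs from $\tfrac12x$ to $0$ inside $V$, and the core of $A$ generates $\pi_1V$. Thus $h_*(x)=xy^{\pm1}$, and
$$\pi\Phi(E_{xy})=E_{xy}^{\pm1}.$$

It remains to determine the sign. A rotation $g$ of the cube preserves $H$ and induces the corresponding signed permutation of $F_3$. It conjugates $\Phi(E_{xy})$ to $\Phi(E_{gx,gy})$, and $E_{xy}$ to $E_{gx,gy}$. Rotations act transitively on ordered pairs of orthogonal letters, so the sign is the same for all pairs.

If the sign were negative, relation (G3) would remain true in $\mathrm{Out}(F_3)$ after inverting every generator. But in $\mathrm{GL}_3(\mathbb Z)$, the images of $E_{xy}$ and $E_{yu}$ generate a Heisenberg group, so their commutator is unchanged when both are inverted. The elementary matrix representing $E_{xu}$ would then equal its inverse, which is false. So the sign is positive. ∎

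**Proof of Theorem B.** The map $\nu$ preserves $H$ and induces $\varepsilon$ on $\pi_1H$. Together with Lemma 4, this shows that $\Phi$ takes values in $\mathcal H^{\pm}$ and that $\pi\Phi$ fixes a generating set of $\mathrm{Out}(F_3)$. Hence $\pi\Phi=\mathrm{id}$. The image commutes with $\iota$ by (L). The subgroup $\Phi(\mathrm{SOut}(F_3))$ is generated by products of Dehn twists, so it preserves orientation. ∎

**Proof of Theorem A.** Suppose $\Psi(\varphi)=1$. Then $\varphi\in\mathrm{SOut}(F_3)$, since elements of the other coset map to orientation-reversing classes.

By (L) and isotopy lifting, $\Phi(\varphi)$ is the class of a deck transformation of $f$. It is therefore $1$ or $[\iota]$. The hyperelliptic involution acts as $-1$ on $H_1(\Sigma)$, and so on its quotient $H_1(H)=\mathbb Z^3$. This action on $\mathbb Z^3$ has determinant $-1$. By Theorem B, $\Phi(\varphi)$ acts on $H_1(H)$ as $\varphi$ does, with determinant $1$. Hence $\Phi(\varphi)=1$, and $\varphi=\pi\Phi(\varphi)=1$. Thus $\Psi$ is injective.

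Bigelow and Budney [BB, Theorem 2.1 and its proof] showed that, for $n\ge4$, the group $\mathrm{Mod}(S_{0,n})$ has a faithful complex representation of dimension $n\binom{n-1}{2}$. For $n=8$, this gives a faithful representation of $\mathrm{SOut}(F_3)$ of dimension $168$. The induced representation of $\mathrm{Out}(F_3)$ is faithful and has dimension $336$.

The last assertion of the theorem now follows from [FP] and the classical cases $n\le2$. ∎

## 6. Proof of Corollary C

Let $\Gamma_0$ be the preimage under $\Psi$ of the pure mapping class group $\mathrm{PMod}(S_{0,8})$. It is a normal subgroup of finite index. Since $P_7\cong\mathrm{PMod}(S_{0,8})\times\mathbb Z$ [FM, §9.3], it embeds in $P_7$.

1. Forgetting marked points exhibits $\mathrm{PMod}(S_{0,8})$ as an iterated extension of five finitely generated free groups. Subgroups of poly-free groups are poly-free. Any two elements of a pure braid group either commute or generate a free group of rank two [LM].

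2. Asymptotic dimension is subadditive in extensions [BD], so $\mathrm{PMod}(S_{0,8})$ has asymptotic dimension at most $5$. This bound passes to subgroups and to finite-index overgroups.

3. Mapping class groups have rapid decay [BM], and this property passes to subgroups and finite-index overgroups [Jol]. They also satisfy the Farrell–Jones conjecture with coefficients and finite wreath products, which has the same two inheritance properties [BaB, Lü].

4. The group $B_7$ acts properly and cocompactly on a proper CAT(0) space $Y$ [Je]. So $\Gamma_0$ acts properly on $Y$ by semisimple isometries. The induced action of $\mathrm{Out}(F_3)$ on $Y^m$, where $m$ is the index of $\Gamma_0$, is proper. The normal subgroup $\Gamma_0$ acts semisimply on each factor, and hence on $Y^m$. Every element of $\mathrm{Out}(F_3)$ has a positive power in $\Gamma_0$, so it is semisimple [BH, Chapter II.6]. ∎

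## 7. Proof of Theorem D

Linearity follows from Theorem A.

Let $k$ be a local field, and let $\mu$ be the Cartan projection of $\mathrm{GL}_d(k)$. A representation $\rho$ is a quasi-isometric embedding if $\|\mu(\rho(g))\|$ is comparable to the word length $|g|$, up to multiplicative and additive constants. Commutators are left-normed, with $[g,h]=g^{-1}h^{-1}gh$.

**Theorem (Tsouvalas [Ts, Corollary 1.2]).** *Let $\Gamma$ be finitely generated, let $N\lhd\Gamma$, and let $\rho:\Gamma\times_N\Gamma\to\mathrm{GL}_d(k)$ be a representation. There is a constant $K$ such that, for all $w_1,\dots,w_{d+1}\in N$,*
$$\big\|\mu\big(\rho(1,[w_1,\dots,w_{d+1}])\big)\big\|\le K\sum_i|w_i|_\Gamma .$$

Take $\Gamma=\langle a,b\rangle$ and $N=[\Gamma,\Gamma]$. Let $j(u,v)$ be the outer class of the automorphism that fixes $a,b$ and sends $c$ to $u^{-1}cv$. This defines a homomorphism $j:\Gamma\times_N\Gamma\to\mathrm{IO}_3$.

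Let $\rho:\mathrm{IO}_3\to\mathrm{GL}_d(k)$ be a representation. Following [Ts], put
$$u_n=[a^n,b^n],\qquad g_n=\big[[u_n,b^n],\underbrace{u_n,\dots,u_n}_{d}\big],$$
and let $\varphi_n=j(1,g_n)$. The theorem, applied to $\rho\circ j$, gives
$$\|\mu(\rho(\varphi_n))\|=O(n).\tag{2}$$
We show that the word length of $\varphi_n$ in $\mathrm{IO}_3$ grows faster than linearly.

Put $\beta=2d+3$. Let $R$ be the free associative algebra $\mathbb R\langle A,B,C\rangle$ modulo terms of degree greater than $\beta+1$. The Magnus expansion $a\mapsto1+A$, $b\mapsto1+B$, $c\mapsto1+C$ gives an action of $\mathrm{Aut}(F_3)$ on $R$.

Let $M$ be the quotient of $R$ by the linear span of all elements $rs-sr$. It is a finite-dimensional graded space with a basis of cyclic words. Inner automorphisms act trivially on $M$. Each element of $\mathrm{IO}_3$ acts as the identity plus an operator that strictly raises degree.

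Expand a product of $m$ generators of $\mathrm{IO}_3$ or their inverses in this form. A term contributing to a matrix entry from degree $2$ to degree $\beta+1$ contains at most $\beta-1$ degree-raising factors. Hence every such entry is $O(m^{\beta-1})$.

On the other hand, the Magnus expansion of $g_n$ is $1+n^\beta L$ plus terms of degree greater than $\beta$. Here
$$L=\big[[[A,B],B],\underbrace{[A,B],\dots,[A,B]}_{d}\big]$$
is a Lie element of degree $\beta$. It is nonzero, because linearly independent elements of a free Lie algebra do not commute.

Since $\varphi_n$ sends $C$ to $(1+C)g_n-1$, we have in $M$
$$\varphi_n(C^2)=C^2+2n^\beta\,CL.$$
Cyclic words containing exactly one $C$ correspond bijectively to ordinary words in $A,B$. So $CL\ne0$ in $M$. It follows that, for some $\kappa>0$,
$$|\varphi_n|_{\mathrm{IO}_3}\ge\kappa\, n^{\beta/(\beta-1)}.$$
Together with (2), this shows that $\rho$ is not a quasi-isometric embedding. ∎

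## 8. Comparison with two statements in the literature

**Virtual sections.** The survey [AHHW, §3.B] quotes a theorem of Hensel that the map from the genus $g$ handlebody group to $\mathrm{Out}(F_g)$ has no virtual section. Some lower bound on $g$ is needed in that statement, since $\mathrm{Out}(F_2)$ is virtually free. Theorem B shows that $g=3$ must also be excluded. It also answers [AHHW, Problem 17], on quasi-sections, positively in genus three.

**Dimension six.** The action of $\mathrm{Out}(F_3)$ on $H_1(\Sigma;\mathbb Q)$ does not factor through $\mathrm{GL}_3(\mathbb Z)$. Indeed, $E_{xy}E_{\bar xy}\in\mathrm{IO}_3$ maps to an alternating product of twists about four curves with classes $h$, $h+m$, $h+m+m'$, $h+m'$, where $m,m'$ are independent meridian classes. This product acts nontrivially on homology.

The abstract of [Ki] states that representations of dimension at most six, in characteristic other than $2$ or $3$, factor through $\mathrm{GL}_3(\mathbb Z)$. The case of dimension exactly six cannot hold as stated, for a reason independent of our construction.

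To see this, let $U=\mathbb Q^3$. The group $\mathrm{Aut}(F_3)$ acts on the free two-step nilpotent Lie algebra $U\oplus\Lambda^2U$ through
$$\mathrm{Hom}(U,\Lambda^2U)\rtimes\mathrm{GL}(U)\le\mathrm{GL}_6(\mathbb Q).$$
Inner automorphisms land in the submodule of maps $v\mapsto u\wedge v$, for $u\in U$. By complete reducibility, there is a $\mathrm{GL}(U)$-equivariant projection of $\mathrm{Hom}(U,\Lambda^2U)$ with this submodule as kernel. Applying it to the first factor gives a six-dimensional representation of $\mathrm{Out}(F_3)$ in which $c\mapsto c[a,b]$ acts nontrivially.

## References

- **[AG]** N. Avni, T. Gelander, *Cosets with constant characteristic polynomial*, arXiv:2609.27204.
- **[AHHW]** N. Andrew, S. Hensel, S. Hughes, R. D. Wade, *Problems on handlebody groups*, arXiv:2502.21177.
- **[BaB]** A. Bartels, M. Bestvina, *The Farrell–Jones conjecture for mapping class groups*, Invent. Math. 215 (2019).
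- **[BB]** S. Bigelow, R. Budney, *The mapping class group of a genus two surface is linear*, Algebr. Geom. Topol. 1 (2001), 699–708.
- **[BD]** G. Bell, A. Dranishnikov, *A Hurewicz-type theorem for asymptotic dimension and applications to geometric group theory*, Trans. Amer. Math. Soc. 358 (2006).
- **[BH]** M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- **[BHT]** T. Brendle, H. Hamidi-Tehrani, *On the linearity problem for mapping class groups*, Algebr. Geom. Topol. 1 (2001).
- **[Bi]** S. Bigelow, *Braid groups are linear*, J. Amer. Math. Soc. 14 (2001).
- **[BM]** J. Behrstock, Y. Minsky, *Centroids and the rapid decay property in mapping class groups*, J. London Math. Soc. 84 (2011).
- **[Br]** M. Bridson, *The rhombic dodecahedron and semisimple actions of Aut(Fₙ) on CAT(0) spaces*, arXiv:1102.5664.
- **[Bu]** J. Button, *Minimal dimension faithful linear representations of common finitely presented groups*, arXiv:1610.03712.
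- **[BV]** M. Bridson, K. Vogtmann, *Automorphism groups of free groups, surface groups and free abelian groups*, arXiv:math/0507612.
- **[DFG]** J. Dyer, E. Formanek, E. Grossman, *On the linearity of automorphism groups of free groups*, Arch. Math. 38 (1982).
- **[FM]** B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
- **[FP]** E. Formanek, C. Procesi, *The automorphism group of a free group is not linear*, J. Algebra 149 (1992), 494–499.
- **[Ge]** S. Gersten, *A presentation for the special automorphism group of a free group*, J. Pure Appl. Algebra 33 (1984), 269–279.
- **[GL]** F. Grunewald, A. Lubotzky, *Linear representations of the automorphism group of a free group*, Geom. Funct. Anal. 18 (2009).
- **[He]** A. Heald, *Short presentations for Autₙ⁺ and Outₙ⁺*, arXiv:2012.14923.
- **[Je]** S. G. Jeong, *The seven-strand braid group is CAT(0)*, arXiv:2009.09350.
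- **[Joh]** J. Johnson, *Automorphisms of the three-torus preserving a genus three Heegaard splitting*, arXiv:0708.2683.
- **[Jol]** P. Jolissaint, *Rapidly decreasing functions in reduced C\*-algebras of groups*, Trans. Amer. Math. Soc. 317 (1990).
- **[Ki]** D. Kielak, *Low dimensional free and linear representations of Out(F₃)*, arXiv:1202.0923.
- **[Ko]** M. Korkmaz, *On the linearity of certain mapping class groups*, Turkish J. Math. 24 (2000).
- **[Kr1]** D. Krammer, *The braid group B₄ is linear*, Invent. Math. 142 (2000).
- **[Kr2]** D. Krammer, *Braid groups are linear*, Ann. of Math. 155 (2002).
- **[LM]** C. Leininger, D. Margalit, *Two-generator subgroups of the pure braid group*, Geom. Dedicata 147 (2010).
- **[Lü]** W. Lück, *Isomorphism Conjectures in K- and L-Theory*, Springer, 2025.
- **[Se]** V. Sergiescu, *Graphes planaires et présentations des groupes de tresses*, Math. Z. 214 (1993).
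- **[Ts]** K. Tsouvalas, *Cartan projections of fiber products and non quasi-isometric embeddings*, arXiv preprint, 2022.
- **[TW]** V. Turchin, T. Willwacher, *Hochschild–Pirashvili homology on suspensions and representations of Out(Fₙ)*, Ann. Sci. Éc. Norm. Supér. 52 (2019).
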